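\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Fb}{\overline F}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\Teich}{\mathcal T}
\newcommand{\calC}{\mathcal C}
\newcommand{\calL}{\mathcal L}
\newcommand{\calX}{\mathcal X}
\newcommand{\calA}{\mathcal A}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fz}{\mathfrak z}
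\newcommand{\Cc}{\overline{\mathfrak a}^+}
\newcommand{\vL}{\vec L}
\newcommand{\eps}{\varepsilon}
\newcommand{\CharMax}{\Xi_{\rm Max}}
\newcommand{\bd}{\partial^{\rm WL}\Xi_{\rm Max}}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sr}{sr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[The boundary of maximal character varieties]{Dimension and local topology of the Weyl chamber length boundary of maximal character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be the fundamental group of a closed oriented surface of genus $g\geq2$, and $G$ a Hermitian Lie group with maximal tube type subgroup $G_T$. We show that the Weyl chamber length boundary of the space of maximal representations of $\Gamma$ in $G$ has dimension $d=(2g-2)\dim G_T-1$, and that it is a sphere exactly when all simple factors of $G$ have real rank one. For $\PSL(2,\R)^n$, where Burger, Iozzi, Parreau and Pozzetti identified the boundary, the compactification is a closed ball. If $G$ is simple of higher rank, the boundary contains the product of an interval and $d-1$ copies of any finite star, arbitrarily close to a point of positive systole.
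\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a closed connected oriented surface $\Sigma$ of genus $g\geq 2$, with fundamental group $\Gamma$. Throughout, $G$ is a connected semisimple Lie group, with trivial centre and no compact factor, whose symmetric space is Hermitian. We write $\CharMax(\Gamma,G)$ for the space of conjugacy classes of maximal representations $\Gamma\to G$, see \cite{BIW}. The Jordan projection $\vL\colon G\to\Cc$ onto a closed Weyl chamber gives each representation a length function $\vL_\rho=\vL\circ\rho$. Parreau's \emph{Weyl chamber length compactification} \cite{Par} adds to the character variety the projective limits of these functions along diverging sequences. They form a compact set
\[
\bd(\Gamma,G)\subset\PP\big((\Cc)^\Gamma\big).
\]

For $G=\PSL(2,\R)$ this is Thurston's sphere $\PP\ML$ of projective measured laminations \cite{FLP}. Burger, Iozzi, Parreau and Pozzetti \cite[Theorem 1.1]{BIPP} proved that for $G=\PSL(2,\R)^n$ the boundary is $\PP(\ML^n)$, a sphere of dimension $n(6g-6)-1$, and they raised the problem of the topology of the compactification for other groups. We extend their dimension formula to every Hermitian group, and we determine exactly when the boundary is a sphere.

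Let $G_T\subset G$ be the connected semisimple subgroup without compact factors associated to a maximal subdomain of tube type. It has the same real rank as $G$, and equals $G$ when $G$ is of tube type. Set
\[
D=(2g-2)\dim G_T,\qquad d=D-1 .
\]

\begin{Theorem}\label{t-main}
The boundary $\bd(\Gamma,G)$ is the join of the boundaries associated to the simple factors of $G$, and its covering dimension is $d$. The following are equivalent:
\begin{enumerate}
\item it is homeomorphic to a sphere;
\item it is a topological manifold;
\item it is homeomorphic to a polyhedron;
\item every simple factor of $G$ has real rank one.
\end{enumerate}
If these hold and $G$ has $n$ factors, the boundary is $\PP(\ML^n)$. For $G=\PSL(2,\R)^n$ the compactification is a closed ball of dimension $n(6g-6)$.
\end{Theorem}

For example, the dimension is $(2g-2)r(2r+1)-1$ for $\operatorname{PSp}(2r,\R)$, it is $(2g-2)(4p^2-1)-1$ for $\operatorname{PU}(p,q)$ with $p\leq q$, and it is $(g-1)(m+1)(m+2)-1$ for $\operatorname{PSO}_0(2,m)$. The groups of the last family all have the Weyl chamber of $\PSL(2,\R)\times\PSL(2,\R)$, up to symmetry, but the dimensions of their boundaries are unbounded.

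\medskip

Theorem~\ref{t-main} rests on a local statement. A \emph{star} is the cone over a non-empty finite set. We call a boundary point \emph{branched} if, for every star $Y$, each of its neighbourhoods contains a subspace homeomorphic to $Y^{d-1}\times[0,1]$. A boundary point $[\vL]$ has \emph{positive systole} if $\inf_{\gamma\neq1}\|\vL(\gamma)\|>0$. The diagonal homomorphism $\SL(2,\R)\to G$ embeds Thurston's sphere in $\bd(\Gamma,G)$.

\begin{Theorem}\label{t-local}
Let $G$ be simple, of real rank at least two.
\begin{enumerate}
\item There is a branched point of positive systole.
\item Every point of Thurston's sphere is branched.
\item No neighbourhood of a branched point is a manifold or a polyhedron, or embeds in $\R^{2d-2}$.
\end{enumerate}
\end{Theorem}

For $\PSL(2,\R)\times\PSL(2,\R)$ the points of positive systole are the homothety classes of half-translation structures on $\Sigma$ \cite{BIPP}, and they form a manifold. For $\Sp(2r,\R)$ they form an open domain of discontinuity for the mapping class group \cite{BIPPsys}. By Theorem~\ref{t-local} and Remark~\ref{r-linear}, for $r\geq2$ this domain has dimension $d$ and is not a manifold. The branching in (1) is found in the boundary of a single component, so it is not caused by different components meeting at infinity.

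\medskip

The main difficulty is the lower bound on the dimension, since length functions can forget a great deal: for $\operatorname{PU}(1,m)$ they forget the compact factor entirely. We twist a representation over a non-Archimedean field along a separating curve. For large twists, lengths are governed by a monoid in a Levi subgroup. We arrange that the closure of this monoid is a non-discrete group, and we show that its spectral radii then determine the absolute value of every polynomial in its traces. The traces control all deformations except the twist itself. This allows us to read $D$ independent parameters from the length function.

Describing boundary points by valuations goes back to Morgan and Shalen \cite{MS}, and was developed for higher rank in \cite{Ale08,Par,BIPPrsp}. Our upper bound is an application of a theorem of Alessandrini \cite{Ale}. That a closed Zariski dense group over a valued field remembers its trace field is an idea familiar from the work of Weisfeiler \cite{Wei} and Pink \cite{Pink}. We implement it with a trace identity of Razmyslov \cite{Row}. Our stars are made of discs, as in Berkovich's theory \cite{Ber}, and our construction starts from a twisted diagonal representation as in \cite{GW}.

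The closest earlier results, besides \cite{BIPP}, are those of Martone, Ouyang and Tamburelli \cite{MOT}. They proved that their compactification of $\CharMax(\Gamma,\PSL(2,\R)^2)$ by cores of products of trees is a closed ball. For boundaries of Hitchin components see Reid \cite{Reid}. We do not determine the homotopy type of $\bd(\Gamma,G)$ for simple $G$ of higher rank, and we do not decide which individual components have branched boundary points.

\medskip
\noindent\textbf{Structure of the paper:}
\S\ref{s-comp} treats products, the upper bound and factors of rank one. The algebraic results on monoids are in \S\ref{s-monoid}, and the monoid attached to a twist is studied in \S\ref{s-twist}. In \S\ref{s-base} we construct the point of positive systole. Both theorems are proved in \S\ref{s-stars}.

\section{The Weyl chamber length compactification}\label{s-comp}

\subsection{The cone of length functions}
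We view $G$ as a semialgebraic matrix group through the adjoint representation, and write $\sr$ for the spectral radius. Fix a basis $(\omega_i)$ of $\fa^*$ and algebraic representations $\pi_i$ of $G$ with
\begin{equation}\label{e-jordan}
\omega_i(\vL(x))=\log\sr(\pi_i(x)).
\end{equation}

Maximal representations form a union of components of $\Hom(\Gamma,G)$. If $\calC$ is a union of some of these components, let $\calL(\calC)$ be the cone of pointwise limits of sequences $\vL_{\rho_k}/t_k$, with $\rho_k\in\calC$ and $t_k\to\infty$. We write $\calL(G)$ when $\calC$ consists of all maximal representations. Parreau \cite{Par} shows that along any diverging sequence of conjugacy classes, after division by the minimal displacement, a subsequence of the length functions has a non-zero limit. Hence
\[
\bd(\Gamma,G)=\PP(\calL(G)).
\]

Let $F=\R((\eps^\R))$ be the field of Hahn series. It is real closed, and complete for the absolute value $|\sum a_s\eps^s|=e^{-\min\{s:a_s\neq0\}}$. Non-zero complex numbers have absolute value $1$ in the algebraic closure $\Fb=F[\sqrt{-1}]$. Let $F_0\subset F$ be the real closure of $\Q(\eps)$.

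Matrices over $\Fb$ carry the maximum norm. Their spectral radius is taken with respect to $|\cdot|$. It equals $\max_k|\chi_k|^{1/k}$, where the $\chi_k$ are the coefficients of the characteristic polynomial, and so it is continuous. Formula \eqref{e-jordan} defines $\vL$ on $G(F)$. We write $\calC(F)$ for the extension of the semialgebraic set $\calC$ to $F$, and use the transfer principle \cite{BCR} freely.

\begin{Lemma}\label{l-cone}
\begin{enumerate}
\item If $\rho\in\calC(F)$, then $\vL_\rho\in\calL(\calC)$.
\item $\calL(G_1\times G_2)=\calL(G_1)\times\calL(G_2)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Call \emph{box} a set $U$ of functions defined by finitely many conditions $p<\omega_i(\vL(\gamma))<p'$ with $p,p'\in\Q$. The set $I(U)$ of real numbers $s>1$ such that $\vL_\rho/\log s\in U$ for some $\rho\in\calC$ is semialgebraic. A function lies in $\calL(\calC)$ if and only if $I(U)$ is unbounded for every box $U$ containing it.

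If $\rho\in\calC(F)$ and $\vL_\rho\in U$, then $\eps^{-1}\in I(U)(F)$, so $I(U)$ is unbounded. This gives (1). An unbounded semialgebraic subset of $(1,\infty)$ contains a half-line, so two such sets have unbounded intersection. This gives (2).
\end{proof}

\subsection{The upper bound}
\begin{Lemma}\label{l-upper}
$\dim\bd(\Gamma,G)\leq d$.
\end{Lemma}

\begin{proof}
A maximal representation preserves a maximal subdomain of tube type \cite[Theorem 5]{BIW}, so it is conjugate into the normalizer of $\fg_T=\operatorname{Lie}(G_T)$. The identity component of this normalizer is the product of $G_T$ and a commuting compact group. The functions $\sr(\pi_i\rho(\gamma))$ therefore factor semialgebraically through the character variety of $\Gamma$ in $\Aut(\fg_T)$.

That variety has dimension at most $D$. Indeed, by \cite{Gol} the stratum of reductive representations with centralizer conjugate to $C$ has dimension at most
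\[
\dim H^1(\Gamma,\fg_T^C)=(2g-2)\dim\fg_T^C+2\dim H^0(\Gamma,\fg_T^C),
\]
and $H^0(\Gamma,\fg_T^C)$ is a toral subalgebra centralized by $\fg_T^C$, so its dimension is at most half the codimension of $\fg_T^C$.

Alessandrini \cite{Ale} proved that if $V\subset\R_{>0}^N$ is semialgebraic, then the limits of sequences $\log(v_k)/t_k$, with $v_k\in V$ and $t_k\to\infty$, form a finite union of polyhedral cones of dimension at most $\dim V$. So the restrictions of the elements of $\calL(G)$ to any finite subset of $\Gamma$ lie in such a union, of dimension at most $D$.

By compactness of the boundary, there is a finite set $\Gamma_0\subset\Gamma$ on which no non-zero element of $\calL(G)$ vanishes identically. The boundary is homeomorphic to the slice $\sum_{i,\gamma\in\Gamma_0}|\omega_i(\vL(\gamma))|=1$ of $\calL(G)$. Restriction to larger and larger finite sets gives maps from this slice to polyhedra of dimension at most $D-1$, with arbitrarily small fibres. The bound follows.
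\end{proof}

\subsection{Factors of rank one}
Fix a point $X_0$ of the Teichm\"uller space $\Teich$. The left earthquake map $E\colon\ML\to\Teich$ based at $X_0$ is a homeomorphism \cite{Thu,Ker}, and the hyperbolic lengths satisfy
\begin{equation}\label{e-quake}
|L_{E(\mu)}(\gamma)-L_{X_0}(\gamma)|\leq i(\mu,\gamma),\qquad
|L_{E(\mu)}(\gamma)-i(\mu,\gamma)|\leq L_{X_0}(\gamma).
\end{equation}
We recall why. By continuity we may take $\mu$ to be a weighted multicurve. The first inequality is the triangle inequality, applied to the earthquake and to its inverse. For the second, the earthquake multiplies the holonomy of $\gamma^k$ by a product of translations along disjoint, coherently oriented geodesics. This product has translation length at least $k\,i(\mu,\gamma)$ \cite{Thu}. Letting $k\to\infty$ gives $L_{E(\mu)}(\gamma)\geq i(\mu,\gamma)-L_{X_0}(\gamma)$.

\begin{Proposition}\label{p-rankone}
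If $G$ has $n$ simple factors, all of rank one, then its boundary is the sphere $\PP(\ML^n)$. The compactification of $\CharMax(\Gamma,\PSL(2,\R)^n)=\Teich^n$ is a closed ball.
\end{Proposition}

\begin{proof}
A factor of rank one is $\operatorname{PU}(1,m)$. Its maximal representations act on a complex geodesic as Fuchsian groups, and every Fuchsian group occurs. Its cone of length functions is thus $\ML$, and Lemma~\ref{l-cone} gives the first claim.

Choose a homeomorphism $\ML\cong\R^{6g-6}$ that commutes with positive scalars. By the second inequality in \eqref{e-quake}, the homeomorphism $E^n\colon\ML^n\to\Teich^n$ extends continuously to the radial compactification of $\R^{n(6g-6)}$, by the identity of $\PP(\ML^n)$. The extension is a continuous bijection from a closed ball to a Hausdorff space.
\end{proof}

\section{Recovering absolute values from spectral radii}\label{s-monoid}

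This section does not involve the surface. We give a criterion for the closure of a monoid to be a group, and then show what the spectral radii of such a monoid determine.

\begin{Lemma}\label{l-group}
Let $\fh$ be a semisimple Lie algebra over $\Q$, and let $\Lambda\subset\Aut(\fh)$ be a group that is bounded in $\End(\fh\otimes\R)$ and has no non-zero fixed vector. Let $S\subset\Aut(\fh\otimes F)$ be a finitely generated monoid of matrices of norm at most $1$, whose reduction to the residue field is $\Lambda$. Then the inverse of each element of $S$ is a limit of elements of $S$.
\end{Lemma}

\begin{proof}
Let $R$ be the $\Q$-algebra generated by the entries of the generators, and $I=\{x\in R:|x|<1\}$. Then $R/I=\Q$ and $I$ is finitely generated. Hence $R/I^k$ is finite dimensional, and $\sup_{x\in I^k}|x|\to0$. It suffices to show that the image $S_k$ of $S$ modulo $I^k$ is a group for all $k$. This holds for $k=1$; suppose it holds for $k$.

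The automorphisms over $R/I^{k+1}$ that are trivial modulo $I^k$ form the $\Q$-vector space $V=\fh\otimes I^k/I^{k+1}$, on which $S_{k+1}$ acts by conjugation through $\Lambda$. Put $M=S_{k+1}\cap V$, an additive monoid. For $s\in S_{k+1}$ there is $s'\in S_{k+1}$ with $v_0=ss'\in M$. It remains to show that $M$ is a group.

For $v\in M$ and $N\geq1$ we have $sv^Ns'=N(s\cdot v)+v_0\in M$. So the closed convex cone generated by $M$ in $V\otimes\R$ is invariant under the compact closure of $\Lambda$. Every orbit of this compact group has average $0$, so a linear form that is non-negative on the cone vanishes on it. The closed cone is thus a subspace, and the convex cone generated by $M$, being dense in that subspace, equals it.

For $v\in M$, write $-v$ as a non-negative combination of linearly independent elements of $M$. The coefficients are rational, so $-Nv\in M$ for some $N\geq1$. Then $-v=-Nv+(N-1)v\in M$.
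\end{proof}

Let $\fs$ be a simple Lie algebra over $\Fb$, of dimension $\nu$. Call a monoid $S\subset\Aut(\fs)$ \emph{thick} if it spans $\End(\fs)$, contains an element of spectral radius $>1$, and its closure $\overline S$ is a non-discrete group.

\begin{Proposition}\label{p-detect}
Let $S$ be thick, and let $f\neq0$ be a polynomial over $\Q$ in the traces of elements of $S$. There are $u,u'\in S$ and an integer $m\geq1$ such that
\begin{equation}\label{e-detect}
\|u'-(mf)^2u\|\cdot\|u\|^{\nu-1}<|f|^2\sr(u)^\nu .
\end{equation}
For any matrices $u,u'$ and scalar $f$, this inequality implies $\sr(u')=|f|^2\sr(u)$.
\end{Proposition}

\begin{proof}
If \eqref{e-detect} holds, then the $k$-th characteristic coefficients of $(mf)^{-2}u'$ and $u$ differ by at most $\|(mf)^{-2}u'-u\|\,\|u\|^{k-1}<\sr(u)^k$. This gives the last assertion. Since \eqref{e-detect} is an open condition, it is enough to find $u,u'$ in $\overline S$.

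\smallskip
\emph{Step 1: multiplying by $f$ inside $\ZZ[S]$.}
The Capelli polynomial
\[
\operatorname{Cap}(x;y)=\sum_{\pi\in\mathfrak S_{\nu^2}}\operatorname{sgn}(\pi)\,y_0x_{\pi(1)}y_1\cdots x_{\pi(\nu^2)}y_{\nu^2}
\]
is multilinear, alternating in $x$, and not identically zero on $\End(\fs)$ \cite{Row}. Left multiplication by $s$ on $\End(\fs)$ has trace $\nu\tr(s)$, so
\[
\nu\tr(s)\operatorname{Cap}(x;y)=\sum_k\operatorname{Cap}(x_1,\dots,sx_k,\dots,x_{\nu^2};y).
\]
The $\Q$-span $\mathcal I\subset\Q[S]$ of the values of $\operatorname{Cap}$ on $S$ is therefore stable under multiplication by $f$. Its $\Fb$-span is a non-zero two-sided ideal, hence all of $\End(\fs)$. Choose a basis $(\beta_k)$ of $\End(\fs)$ in $\mathcal I\cap\ZZ[S]$, and let $\mathcal E$ consist of the $\beta_k$ and the $\beta_k+\beta_l$. Choose $m$ with $mf\mathcal E\subset\ZZ[S]$, and write $f$ for $mf$ from now on.

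\smallskip
\emph{Step 2: a quadratic map.}
Take $\delta\in S$ with $\kappa=\sr(\delta)>1$. Grouping the generalized eigenspaces of $\delta$ by the absolute value of the eigenvalue gives a grading $\fs=\bigoplus\fs_\theta$, with $\kappa^{-1}\leq\theta\leq\kappa$. Let $P^\pm$ be the projections onto $\fs_{\kappa^{\pm1}}$. Then $P^-P^+=0$ and $P^-(\ad X)P^+=0$ for all $X$. The quadratic map
\[
Q(X)=\tfrac12P^-(\ad X)^2P^+
\]
is non-zero. Indeed the grading is defined by a torus, so $\fs_\kappa$ and $\fs_{1/\kappa}$ contain opposite root vectors $E^+,E^-$, and $(\ad E^-)^2E^+\neq0$.

Fix $X_0$ with $Q(X_0)\neq0$. Any $X$ of norm $1$ is sent to $X_0$ by an endomorphism $\sum a_k\beta_k$ with uniformly bounded coefficients. Expanding $Q(\sum a_k\beta_kX)$ by polarization, we find $C$ such that
\begin{equation}\label{e-quad}
\|X\|^2\leq C\max_{\beta\in\mathcal E}\|Q(\beta X)\|\qquad\text{for all }X\in\fs.
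\end{equation}

\smallskip
\emph{Step 3: elements close to the identity.}
As $\overline S$ is not discrete, it contains elements $x=\exp(\ad X)$ with $X\neq0$ arbitrarily small. For $\beta\in\mathcal E\cup f\mathcal E$, fix an expression $\beta=\sum m_ks_k$ with $m_k\in\ZZ$ and $s_k\in S$, and put $x^\beta=\prod s_kx^{m_k}s_k^{-1}\in\overline S$. Then $\log x^\beta=\ad(\beta X)+O(\|X\|^2)$, whence
\[
P^-x^\beta P^+=Q(\beta X)+O(\|X\|^3).
\]
Choose $\beta\in\mathcal E$ realizing the maximum in \eqref{e-quad}, and set $x_1=x^\beta$, $x_2=x^{f\beta}$. Given $\eta>0$, for $X$ small enough we get $P^-x_1P^+\neq0$ and
\[
\|P^-(x_2-f^2x_1)P^+\|\leq\eta\|P^-x_1P^+\|.
\]

\smallskip
\emph{Step 4: amplification.}
Below, $C$ denotes constants independent of $\eta$. Integers have absolute value at most $1$, so the Jordan form shows that $\delta^{\pm N}$ has norm at most $C\theta^{\pm N}$ on $\fs_\theta$. Conjugation by $\delta^{-N}$ thus multiplies the norm of the block $P^-\End(\fs)P^+$ by $\kappa^{2N}$, up to a bounded factor, and that of the other blocks by $o(\kappa^{2N})$. For large $N$, the elements $u_k=\delta^{-N}x_k\delta^N$ satisfy $\|u_2-f^2u_1\|\leq C\eta\|u_1\|$.

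Fix a basis of $\End(\fs)$ contained in $S$. For one of its elements $s$ we have $\|u_1\|\leq C|\tr(u_1s)|\leq C\sr(u_1s)$. Put $u=u_1s$ and $u'=u_2s$. Then $\|u\|\leq C\sr(u)$ and $\|u'-f^2u\|\leq C\eta\sr(u)$, which gives \eqref{e-detect} for small $\eta$.
\end{proof}

\section{Twisting along a separating curve}\label{s-twist}

From here to the end of \S\ref{ss-embed}, $G$ is simple, of tube type, and of rank $r\geq2$.

\subsection{Groups of tube type}
We refer to \cite{FK} for the following facts. There is a grading $\fg=\fn^-\oplus\fz\oplus\fn^+$ in which $\fn^+$ is a simple Euclidean Jordan algebra $J$ of rank $r$. For $r\geq3$ it is the algebra of Hermitian $r\times r$ matrices over $\R$, $\C$, the quaternions or, if $r=3$, the octonions. For $r=2$ it is $\R\oplus\R^{m-1}$ with $m\geq3$. We use the standard $\Q$-structure of $J$ and its standard Jordan frame $e_1,\dots,e_r$.

The frame defines a homomorphism $\Phi\colon\SL(2,\R)^r\to G$. Its restriction $\Delta$ to the diagonal kills $-1$. Put
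\[
h=d\Delta\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
n_0=\Delta\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad
z_t=\Delta\begin{pmatrix}t^{1/2}&0\\0&t^{-1/2}\end{pmatrix}.
\]
Then $z_t$ acts by $t^{-1},1,t$ on $\fn^-,\fz,\fn^+$. Let $N^\pm=\exp\fn^\pm$, and let $Z$ be the centralizer of $h$. Let $K$ be the centralizer of the image of $\Delta$. It is a compact group of automorphisms of $J$ containing $\Aut(J)^0$. An element of $K$ that permutes the frame permutes the factors of $\Phi$ accordingly.

We have $\fz=\R h\oplus\fh$, where $\fh$ is the simple Lie algebra spanned by the derivations of $J$ and the multiplications by elements of trace zero. The element $n_0$ acts on $\fh$ as a Cartan involution. Let $\fs$ be a simple ideal of $\fh_\C$. It is all of $\fh_\C$ unless $\fg=\mathfrak{su}(r,r)$. In every case
\[
n_0\fs=\overline\fs,\qquad \fs+\overline\fs=\fh_\C,
\]
and the connected group $Z_\C$ acts irreducibly on $\fs$. We keep the notation $\fs$ after extending scalars to $\Fb$.

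The hyperbolic part of $x\in Z$ has eigenvalues $e^{\lambda_i+\lambda_j}$ on $\fn^+$ and $e^{\lambda_i-\lambda_j}$ on $\fs$, for some real numbers $\lambda_1,\dots,\lambda_r$. Therefore, over $\R$ and over $F$,
\begin{equation}\label{e-ratio}
\sr(x|_\fs)^2=\sr(x|_{\fn^+})\,\sr(x^{-1}|_{\fn^+}).
\end{equation}

\begin{Lemma}\label{l-wq}
There are rational automorphisms $w,q\in K$ of $J$ that permute the frame, such that $w$ exchanges $e_1$ and $e_2$ and fixes the other $e_i$, and $\Lambda=\langle w,q\rangle$ has no non-zero fixed vector in $\fh$.
\end{Lemma}

\begin{proof}
Let $M$ be the identity component of the group of automorphisms fixing each $e_i$, and $\fm$ its Lie algebra. Then $\fh=\fa_0\oplus\fm\oplus\bigoplus_{i\neq j}\fh_{ij}$, where $\fa_0$ consists of the multiplications by trace zero combinations of the $e_i$, and the $\fh_{ij}$ are its root spaces. The centre of $\fm$ is zero except for $\mathfrak{su}(r,r)$, where it is $\sqrt{-1}\,\fa_0$. Let $\fm'=[\fm,\fm]$, and let $\fh'$ be the sum of $\fa_0$, the centre of $\fm$ and the $\fh_{ij}$.

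For $r\geq3$, let $w_0$ and $q_0$ be the conjugations by two signed permutation matrices in $\SO(r)$: the rotation by $\pi/2$ in the first two coordinates, and a matrix inducing an $r$-cycle. For $r=2$ the frame is $\frac12(1,\pm v)$, with $v$ the first basis vector of $\R^{m-1}$. We then take $w_0=\diag(-1,-1,1,\dots,1)\in\SO(m-1)$ and $q_0=\Phi(-1,1)$.

In both cases $\langle w_0,q_0\rangle$ induces all permutations of the frame. It also contains an element that preserves every $\fh_{ij}$ and acts by $-1$ on one of them: $w_0^2$ on $\fh_{13}$ in the first case, $q_0$ on $\fh_{12}$ in the second. So it has no fixed vector in $\fh'$.

Let $x$ be $w_0$ or $q_0$, and let $T$ be a maximal torus of the centralizer of $x$ in $[M,M]$. For generic $t\in T$, the fixed space of $xt$ in $\fm'$ is the Lie algebra of $T$. Two abelian subalgebras of $\fm'$ intersect trivially once one of them is conjugated generically, because a maximal torus acts on the flag manifold with finite generic stabilizer. So some pair in $w_0M\times q_0M$ has no common fixed vector in $\fm'$.

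Having no common fixed vector in $\fh'$, or in $\fm'$, is thus a non-empty Zariski open condition on the irreducible variety $w_0M\times q_0M$. Rational points are Zariski dense in a connected linear algebraic group over $\Q$, so some rational pair satisfies both conditions.
\end{proof}

\subsection{The letters of a representation}
Take standard generators $\gamma_1,\eta_1,\dots,\gamma_g,\eta_g$ of $\Gamma$ and put $c=[\gamma_1,\eta_1]$. Then $\Gamma=A*_{\langle c\rangle}B$, where $A=\langle\gamma_1,\eta_1\rangle$ and $B$ is generated by the other generators. If $z$ commutes with $\rho(c)$, the \emph{twist} $\rho^z$ is equal to $\rho$ on $A$ and to $z\rho z^{-1}$ on $B$. In particular $\rho^{\rho(c)}=\rho\circ\mathsf T$, where $\mathsf T$ is a Dehn twist about $c$. We work in
\[
\calX=\{\rho\in\Hom(\Gamma,G):\rho(c)\in Z\},
\]
on which $\rho^{z_t}$ is defined for all $t>0$.

Let $a\in A$ and $b\in B$. Suppose that $\rho(a)$ and $\rho(b)$ lie in the open Bruhat cells $N^+n_0ZN^+$ and $N^-n_0ZN^-$ respectively, and let $\alpha(a),\beta(b)\in n_0Z$ be their middle factors. We then say that the \emph{letter}
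\[
\ell(b,a)=\beta(b)\alpha(a)\in Z
\]
is defined at $\rho$, and we set $\tau_{b,a}=\tr(\ell(b,a)|_\fs)$. These are rational functions of $\rho$. To a word $\mathbf u=(b_1,a_1)\cdots(b_k,a_k)$ we associate the product $\ell(\mathbf u)$ of its letters and the element $\gamma_{\mathbf u}=b_1a_1\cdots b_ka_k$ of $\Gamma$.

\begin{Lemma}\label{l-letters}
Let $\rho\in\calX(F)$, and suppose that the letters below are defined.
\begin{enumerate}
\item The characteristic polynomial of $t^{-2k}\Ad\rho^{z_t}(\gamma_{\mathbf u})$ is polynomial in $t^{-1}$ and in the entries of $\rho$. Its value at $t^{-1}=0$ is the characteristic polynomial of $\ell(\mathbf u)|_{\fn^+}\oplus0$.
\item $\tau_{b^{-1},a^{-1}}=\overline{\tau_{b,a}}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $p^\pm$ be the projections of $\fg$ onto $\fn^\pm$. The operators $t^{-1}\Ad z_t^{\pm1}$ are polynomial in $t^{-1}$, with constant terms $p^\pm$. The constant term of the operator in (1) is therefore
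\[
p^+\rho(b_1)p^-\rho(a_1)\cdots p^+\rho(b_k)p^-\rho(a_k),
\]
whose image lies in $\fn^+$. Since $N^\pm$ acts trivially on $\fn^\pm$ and $p^\mp N^\pm=p^\mp$, we have $p^-\rho(a)=\alpha(a)$ on $\fn^+$ and $p^+\rho(b)=\beta(b)$ on $\fn^-$. This proves (1).

We have $\alpha(a^{-1})=\alpha(a)^{-1}$ and $\beta(b^{-1})=\beta(b)^{-1}$, so $\ell(b^{-1},a^{-1})=\alpha(a)\ell(b,a)^{-1}\alpha(a)^{-1}$. Now $\alpha(a)$ carries $\overline\fs$ to $\fs$, and an automorphism of $\overline\fs$ has the same trace as its inverse. This proves (2).
\end{proof}

\subsection{Traces of letters detect deformations}
\begin{Proposition}\label{p-rank}
Let $\rho$ be an $\Fb$-point of $\calX$ such that $\rho(c)=z_\lambda$ with $\lambda\neq1$, and $\rho(A)$, $\rho(B)$ are Zariski dense. Then $\calX$ is smooth at $\rho$, and the differentials of the functions $\tau_{b,a}$ defined at $\rho$ span a space of dimension at least $D-1$.
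\end{Proposition}

\begin{proof}
All groups and Lie algebras in this proof are over $\Fb$. The variety $\Hom(\Gamma,G)$ is smooth at $\rho$, with tangent space $Z^1(\Gamma,\fg)$ of dimension $(2g-1)\dim\fg$ \cite{Gol}. The map $v\mapsto v(c)\bmod\fz$ is onto $\fg/\fz$, already on coboundaries. So $\calX$ is smooth at $\rho$, and its tangent space $\{v:v(c)\in\fz\}$ has dimension $D+\dim\fz$. We show that the common kernel of the $d\tau_{b,a}$ has dimension at most $\dim\fz+1$.

Let $v$ be in this kernel, and consider the Zariski closure of $(v,\rho)(A)$ in the tangent group $\fg\rtimes G$. It maps onto $G$, and its intersection with $\fg$ is $G$-invariant, hence is $0$ or $\fg$. In the second case the closure is the whole tangent group. Then, for fixed $b$, the function $\alpha\mapsto\tr(\beta(b)\alpha|_\fs)$ would have zero differential everywhere on $n_0Z$, which is absurd. So the closure is a Levi factor and $v|_A$ is the coboundary of some $X_A\in\fg$. In the same way $v|_B$ is the coboundary of some $X_B$. Since $v(c)\in\fz$, both $X_A$ and $X_B$ lie in $\fz$.

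Conjugation by $Z$ does not change the traces, so we may subtract the coboundary of $X_A$. What remains is the infinitesimal twist by $X=X_B-X_A$, and
\[
0=d\tau_{b,a}(v)=\tr\big(\ad(X-\Ad(\beta(b))X)\,\beta(b)\alpha(a)\big|_\fs\big).
\]
By density this holds with arbitrary $\alpha,\beta\in n_0Z$ in place of $\alpha(a),\beta(b)$. As $Z$ spans $\End(\fs)$, the $\fs$-component of $X-\Ad(\beta)X$ vanishes for all $\beta\in Zn_0$. Hence the $\fs$-components of $X$ and of $\Ad(n_0)X$ both vanish. Since $\fs+n_0\fs$ is the whole of $\fh$ over $\Fb$, the vector $X$ is a multiple of $h$.
\end{proof}

\section{A boundary point of positive systole}\label{s-base}

We construct a representation $\rho_0$ over $F_0$ whose length function has positive systole, and then deform it so that its letters generate a thick monoid.

\subsection{The representation $\rho_0$}
Let $\mu$ be a simple closed curve that fills $\Sigma$ together with $c$. Take a Fuchsian representation into $\SL(2,\R)$ with algebraic entries, and twist it along $\mu$ by the element with eigenvalues $\eps^{\pm1}$. We obtain $j\colon\Gamma\to\SL(2,F_0)$, and $\log\sr j(\gamma)=i(\mu,\gamma)$ by \eqref{e-quake}. After conjugation,
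\[
j(c)=\pm\delta,\qquad\delta=\diag(\lambda^{1/2},\lambda^{-1/2}),\qquad|\lambda|>1.
\]

With $w,q$ as in Lemma~\ref{l-wq}, define $\sigma\colon\Gamma\to\Lambda$ by $\sigma(\eta_1)=q$, $\sigma(\eta_2)=w$, and $\sigma=1$ on the other generators. Set
\[
\rho_1=(\Delta\circ j)\,\sigma,\qquad y=\Phi(\delta^3,\delta^{-3},1,\dots,1),\qquad\rho_0=\rho_1^{\,y}.
\]
This makes sense because $\rho_1(c)=z_\lambda$. Note that
\begin{equation}\label{e-invert}
wyw^{-1}=y^{-1}=n_0yn_0^{-1}.
\end{equation}

For real Fuchsian representations $j'$ with the appropriate orientation, the representations $(\Delta\circ j')\sigma$ are maximal and lie in one component $\calC$. Twisting along a one-parameter subgroup preserves components. By transfer, $\rho_0\in\calC(F)$, and twisting by $z_t$ preserves $\calC(F)\cap\calX(F)$.

\begin{Lemma}\label{l-systole}
The function $\vL_{\rho_0}$ has positive systole. For $t\geq1$ in $F$ and $\gamma\in\Gamma$,
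\[
\|\vL_{\rho_0^{z_t}}(\gamma)-\vL_{\rho_0}(\gamma)\|\leq C_\gamma\log|t|,\qquad
\|\vL_{\rho_0^{z_t}}(\gamma)-\tfrac12\log|t|\;i(c,\gamma)h\|\leq C_\gamma .
\]
\end{Lemma}

\begin{proof}
Let $\Gamma'$ be the kernel of the action of $\Gamma$ on the frame through $\sigma$, and $\Sigma'\to\Sigma$ the corresponding finite cover. Since $\sigma(c)=1$, the components $c_k$ of the preimage of $c$ have degree one.

Write an element of $\Gamma'$ in normal form, apply $\rho_0$, and move the values of $\sigma$ to the right. This gives $\rho_0=\Phi(j_1,\dots,j_r)\sigma$ on $\Gamma'$, where $\sigma(\Gamma')$ commutes with $\Phi$. Up to sign and conjugation, $j_s$ is $j|_{\Gamma'}$ precomposed with a product of powers of the Dehn twists about the $c_k$. For each $k$, the exponents $n_1(k),\dots,n_r(k)$ form a permutation of $(3,-3,0,\dots,0)$.

Twisting $\rho_0$ by $z_t$ twists each $j_s$ by $\log t$ along all the $c_k$. The two estimates therefore follow from \eqref{e-quake} by transfer, first on $\Gamma'$ and then, by taking powers, on $\Gamma$.

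The length function $\log\sr j_s$ is the intersection number with a multicurve $\mu_s$, obtained from the preimage $\mu'$ of $\mu$ by a multitwist about the $c_k$. We claim that the $\mu_s$ together fill $\Sigma'$. Suppose that an essential simple closed curve $\gamma$ misses all of them. Ivanov's inequality \cite[Lemma 4.2]{Iva}, applied to each component of $\mu_{s'}$, gives
\[
\sum_{k:\,n_s(k)\neq n_{s'}(k)}\big(|n_s(k)-n_{s'}(k)|-2\big)\,i(\mu_{s'},c_k)\,i(c_k,\gamma)\leq i(\mu_s,\gamma)+i(\mu_{s'},\gamma)=0 .
\]
Here $i(\mu_{s'},c_k)=i(\mu,c)>0$, the differences of exponents are at least $3$ in absolute value, and every $k$ occurs for some $s,s'$. So $\gamma$ misses all the $c_k$, and then it also misses $\mu'$. This is impossible, because $\mu$ and $c$ fill $\Sigma$.

Thus $\sum_si(\mu_s,\gamma)\geq1$ for all $\gamma\in\Gamma'\setminus\{1\}$. As $\Gamma'$ has finite index, $\vL_{\rho_0}$ has positive systole.
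\end{proof}

If $a,b\notin\langle c\rangle$, then $j(a)$ and $j(b)$ fix neither fixed point of $j(c)$, so $\ell(b,a)$ is defined at $\rho_0$. Up to factors of the form $z_t$, we have $\alpha(a)=n_0\sigma(a)$ and $\beta(b)=yn_0\sigma(b)y^{-1}$. If $\sigma(b)=w^k$ and $\sigma(a)=q^l$, then by \eqref{e-invert} the letter acts on $\fh$ as
\begin{equation}\label{e-model}
yw^kyq^l=\begin{cases}w^kq^l&\text{if $k$ is odd},\\ y^2w^kq^l&\text{if $k$ is even}.\end{cases}
\end{equation}

\subsection{Deforming $\rho_0$}
\begin{Proposition}\label{p-thick}
Every neighbourhood of $\rho_0$ in $\calX(F)$ contains a smooth point $\rho_*$ with coordinates in $F_0$, for which there is a finite set $\calA\subset B\times A$, stable under $(b,a)\mapsto(b^{-1},a^{-1})$ and containing $(\gamma_2,\gamma_1)$, with the following properties.
\begin{enumerate}
\item The letters indexed by $\calA$ are defined at $\rho_*$, and the differentials of their traces at $\rho_*$ span a space of dimension at least $D-1$.
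\item For all $\rho\in\calX(F)$ near $\rho_*$, these letters generate a thick monoid in $\Aut(\fs)$, and $|\tau_{\gamma_2,\gamma_1}(\rho)|>1$.
\end{enumerate}
\end{Proposition}

\begin{proof}
\emph{Step 1: a family through $\rho_0$.}
For $k=1,2$, let $Z_k$ be the centralizer of $\rho_1(\gamma_k)=\Delta(j(\gamma_k))$. It is conjugate to $Z$ by an element of $\Delta(\SL(2,F_0))$. Given $(x_1,x_2)\in Z_1\times Z_2$, replace $\rho_1(\eta_k)$ by $\rho_1(\eta_k)x_k$. This does not change the images of the commutators $[\gamma_k,\eta_k]$. Then twist by $y$. We obtain an irreducible family $\mathcal F\subset\calX$, on which $\rho(c)=z_\lambda$, and in which $\rho_0$ corresponds to $(1,1)$.

For generic $x_1$, the Zariski closure $H$ of $\rho(A)$ is $G$. Indeed $H$ contains $\Delta(j(\gamma_1))$ and $\Delta(j(\eta_1\gamma_1\eta_1^{-1}))$, hence $\Delta(\SL_2)$, hence $qx_1\in Z_1$. Let $\fn_1^\pm$ and $e$ be the conjugates of $\fn^\pm$ and of the unit of $J$ that correspond to $Z_1$. The weights of $Z_1$ on $\fn_1^+$ are roots, so they have multiplicity one, and $e$ has an open orbit. So $e$ is a cyclic vector for a generic element of $Z_1$. Since $e\in\operatorname{Lie}H$, we get $\fn_1^+\subset\operatorname{Lie}H$. Conjugating by $\Delta(\SL_2)$ gives $\fn_1^-\subset\operatorname{Lie}H$, and so $H=G$.

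The same argument applies to $B$. Hence Proposition~\ref{p-rank} applies on a dense Zariski open subset $\mathcal F'\subset\mathcal F$.

\smallskip
\emph{Step 2: choice of the letters.}
Fix an $\Fb$-point of $\mathcal F'$ at which $\ell(\gamma_2,\gamma_1)$ is defined. At this point, finitely many traces have differentials of rank at least $D-1$. Also, $A\cap\ker\sigma$ contains $[A,A]$ and so has Zariski dense image. Hence finitely many of the elements
\begin{equation}\label{e-small}
\ell(\gamma_2,\gamma_1)^{-1}\ell(\gamma_2,a)=\alpha(\gamma_1)^{-1}\alpha(a),\qquad a\in A\cap\ker\sigma,
\end{equation}
span $\End(\fs)$. Let $\calA$ contain the pairs used so far, together with
\[
(\eta_2,\gamma_1),\quad(\eta_2^{-1},\gamma_1),\quad(\eta_2,\eta_1),\quad(\eta_2,\eta_1^{-1}),\quad(\gamma_2,\gamma_1),
\]
and close it under inversion. No entry of a pair in $\calA$ lies in $\langle c\rangle$, since $Z$ misses both open cells. So all these letters are defined at $\rho_0$.

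The rank condition, the spanning condition and the condition that the letters be defined are non-empty and Zariski open in $\mathcal F'$. The $F_0$-points in any neighbourhood of $(1,1)$ are Zariski dense in $Z_1\times Z_2$. We can therefore find $\rho_*$ with coordinates in $F_0$, as close to $\rho_0$ as we wish, satisfying all three conditions. This gives (1). The set $\calA$ does not depend on how close we choose $\rho_*$.

\smallskip
\emph{Step 3: thickness.}
By \eqref{e-model}, at $\rho_0$ the five displayed pairs give letters that act on $\fh$ as $w$, $w^{-1}$, $wq$, $wq^{-1}$ and $y^2$. The first four generate $\Lambda$ as a monoid, and $y^{-2}=wy^2w^{-1}$. So for each letter $\ell$ indexed by $\calA$ there is a product $\ell'$ of these five letters such that $\ell\ell'$ acts trivially on $\fh$ at $\rho_0$. The elements \eqref{e-small} also act trivially at $\rho_0$. Finally, $\tau_{\gamma_2,\gamma_1}(\rho_0)=\tr(y^2|_\fs)$ is a sum of powers of $\lambda$, some with positive exponent, so its absolute value is $>1$.

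By continuity, on some neighbourhood of $\rho_0$ the following hold on $\fh$:
\begin{itemize}
\item the first four letters are at distance $<1$ from $w$, $w^{-1}$, $wq$, $wq^{-1}$;
\item the products $\ell\ell'$ and the chosen elements \eqref{e-small} are at distance $<1$ from the identity;
\item $|\tau_{\gamma_2,\gamma_1}|>1$.
\end{itemize}
Take $\rho_*$ in this neighbourhood, and $\rho$ so near $\rho_*$ that the spanning condition persists. Let $S$ be the monoid generated by the letters of $\rho$.

Apply Lemma~\ref{l-group} to the monoid generated by the first four letters and the products $\ell\ell'$. It shows that $\ell^{-1}=\ell'(\ell\ell')^{-1}$ lies in $\overline S$. Hence $\overline S$ is a group. It contains the chosen elements \eqref{e-small}, say $s_1,\dots,s_N$, so $S$ spans $\End(\fs)$. The letter $\ell(\gamma_2,\gamma_1)$ has spectral radius $>1$.

It remains to see that $\overline S$ is not discrete on $\fs$. We may assume that the basis of $\fs$ consists of vectors of $\fh_\C$, so that $\|s_k-1\|<1$ on $\fs$ as well. If $x\in\overline S$ satisfies $0<\|x-1\|<1$, then $x$ is not scalar, so $[x,s_k]\neq1$ for some $k$. Moreover $\|[x,s_k]-1\|\leq\|x-1\|\,\|s_k-1\|$. Starting from a non-trivial $s_k$ and iterating, we obtain non-trivial elements converging to $1$.
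\end{proof}

\section{Products of stars in the boundary}\label{s-stars}

\subsection{The embedding}\label{ss-embed}
\begin{Proposition}\label{p-embed}
Let $Y$ be a star. Every neighbourhood of $[\vL_{\rho_0}]$ in $\PP(\calL(\calC))$ contains a copy of $Y^{D-2}\times[0,1]$.
\end{Proposition}

\begin{proof}
Let $\mathcal V$ be a neighbourhood of $\vL_{\rho_0}$ in $(\Cc)^\Gamma$, defined by conditions on finitely many elements of $\Gamma$.

\smallskip
\emph{Step 1: large twists return to $\mathcal V$ after Dehn twisting.}
By Lemma~\ref{l-systole}, there is $s_0>0$ such that $\vL_{\rho_0^{z_{t'}}}$ stays in a smaller neighbourhood of $\vL_{\rho_0}$ whenever $t'\geq1$ and $|t'|\leq e^{s_0}$. The characteristic coefficients of $\pi_i\rho^{z_{t'}}(\gamma)$ are Laurent polynomials in $t'$ whose coefficients depend continuously on $\rho$. So there is a neighbourhood $\mathcal N\subset\calC(F)$ of $\rho_0$ in $\calX(F)$ such that $\vL_{\rho^{z_{t'}}}\in\mathcal V$ for all these $t'$ and all $\rho\in\mathcal N$.

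Put $x=z_\lambda\rho(c)^{-1}$. If $\|x-1\|<1$, then $\|x^N-1\|\leq\|x-1\|$ for every $N\geq1$. Hence there is a smaller neighbourhood $\mathcal N'$ of $\rho_0$ such that $\rho^{x^N}\in\mathcal N$ for all $\rho\in\mathcal N'$ and all $N$. For $t=\lambda^Nt'$ we have
\[
\rho^{z_t}\circ\mathsf T^{-N}=(\rho^{x^N})^{z_{t'}}.
\]
Therefore
\begin{equation}\label{e-return}
\vL_{\rho^{z_t}}\circ\mathsf T^{-N}\in\mathcal V\cap\calL(\calC)\qquad\text{if }\rho\in\mathcal N',\ t=\lambda^Nt',\ t'\geq1,\ |t'|\leq e^{s_0}.
\end{equation}

\smallskip
\emph{Step 2: coordinates.}
Choose $\rho_*\in\mathcal N'$ and $\calA$ as in Proposition~\ref{p-thick}. Let $\mathcal O$ be the $\Q$-algebra of functions generated by the $\tau_{b,a}$ with $(b,a)\in\calA$. It is stable under complex conjugation, by Lemma~\ref{l-letters}(2).

Take $D-1$ of these traces with independent differentials at $\rho_*$. Their values at $\rho_*$ generate a field of transcendence degree at most $1$ over $\Q$. So there are $D-2$ polynomials over $\Q$ that vanish at these values and have independent gradients there. We obtain $D-2$ elements of $\mathcal O$ that vanish at $\rho_*$ and have independent differentials. Splitting each $f$ into $f+\overline f$ and $f-\overline f$, we may assume that each is real or purely imaginary. This gives $F$-valued functions
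\[
x_1,\dots,x_{D-2},\qquad x_k(\rho_*)=0,\qquad x_k^2\in\mathcal O,
\]
with independent differentials at $\rho_*$.

By the implicit function theorem over the complete field $F$, there is a map $\psi$ from a closed polydisc around $0\in F^{D-2}$ to $\mathcal N'$, given by convergent power series, with $\psi(0)=\rho_*$ and $x_k(\psi(\xi))=\xi_k$. Put $\varphi=\tau_{\gamma_2,\gamma_1}\overline{\tau_{\gamma_2,\gamma_1}}\in\mathcal O$. After shrinking the polydisc, we may assume that on it:
\begin{itemize}
\item Proposition~\ref{p-thick}(2) holds;
\item the letters and their inverses are given by convergent power series;
\item $|\varphi(\psi(\xi))/\varphi(\rho_*)-1|\leq e^{-1}$.
\end{itemize}
In particular $|\varphi|$ is constant and $>1$ there. Choose an integer $M$ so large that the polydisc contains the one of radius $|\varpi|$, where $\varpi=\varphi(\rho_*)^{-M}$.

\smallskip
\emph{Step 3: a continuous family of length functions.}
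Let $Y$ have $p$ legs, and write its points as pairs $(l,s)$, with $l\in\{1,\dots,p\}$ and $s\in[0,1/2]$ the distance to the centre. Associate to $(l,s)$ the disc
\[
\{\xi:|\xi-l\varpi|\leq e^{-s}|\varpi|\}.
\]
For $s=0$ this disc does not depend on $l$. A point $\mathbf y\in Y^{D-2}$ thus defines a polydisc.

Fix an integer $N$, to be chosen in Step 4. For $\mathbf p=(\mathbf y,s')\in Y^{D-2}\times[0,s_0]$, consider the Gauss norm $|\cdot|_{\mathbf p}$ on Laurent polynomials in $t$ with coefficients that are convergent power series in $\xi$. It is the supremum over $\Fb$-points, with $\xi$ in the polydisc of $\mathbf y$ and $|t|=|\lambda|^Ne^{s'}$. The Gauss norm of a fixed function is the maximum of the norms of the terms of its expansion about the centre of the polydisc, so it is continuous in $\mathbf p$.

Let $\mathcal R$ be the countable ring generated by the entries of the matrices $\pi_i(\psi(\xi)^{z_t}(\gamma))$, $\gamma\in\Gamma$, and by those of the letters of $\psi(\xi)$ on $\fs$ and $\fn^+$, together with $\Q$. Call $(\xi,t)$ \emph{generic for $\mathbf p$} if $|f(\xi,t)|=|f|_{\mathbf p}$ for all $f\in\mathcal R$. If $\mathbf y=((l_k,s_k))_k$, then
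\[
\xi_k=\varpi(l_k+\kappa_k\eps^{s_k}),\qquad t=\lambda^N\kappa_0\eps^{-s'}
\]
is generic for all real $\kappa_0>1,\kappa_1,\dots,\kappa_{D-2}$ outside countably many proper algebraic sets. We use only generic points of this form.

The length function $\vL_{\mathbf p}$ of $\psi(\xi)^{z_t}$ at a generic point is computed from absolute values of elements of $\mathcal R$. So it depends only on $\mathbf p$, and it is continuous in $\mathbf p$.

\smallskip
\emph{Step 4: injectivity.}
Consider the finitely many elements of $\mathcal O$
\[
\varphi\qquad\text{and}\qquad f_{k,l}=\varphi^{2M}x_k^2-l^2\quad(1\leq k\leq D-2,\ 1\leq l\leq p).
\]
On our polydiscs, $f_{k,l}$ differs from $(\xi_k/\varpi)^2-l^2$ by at most $e^{-1}$. Hence
\begin{equation}\label{e-legs}
|f_{k,l}|_{\mathbf p}=\begin{cases}e^{-s_k}&\text{if }l=l_k,\\1&\text{otherwise,}\end{cases}
\end{equation}
and these numbers determine $\mathbf y$.

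For each of these functions $f$, apply Proposition~\ref{p-detect} at a generic point of the central polydisc. We obtain words $\mathbf u,\mathbf u'$ for which \eqref{e-detect} holds. This is a strict inequality between continuous functions of $\mathbf y$, so it still holds after we shorten the legs of $Y$. Thus, for all $\mathbf y$, at generic points,
\begin{equation}\label{e-words}
\log\sr(\ell(\mathbf u')|_\fs)-\log\sr(\ell(\mathbf u)|_\fs)=2\log|f|_{\mathbf p}.
\end{equation}
None of these choices involves $t$ or $N$.

For $H\in\Cc$, list the eigenvalues of $\ad H$ in decreasing order, with multiplicity. Let $\chi(H)$ be half the difference between the first one and the one in position $\dim\fn^+$. The function $\chi$ is positively homogeneous.

The entries of $\psi$, of the letters and of their inverses are bounded on the polydisc. By Lemma~\ref{l-letters}(1) and the Newton polygon, we can therefore choose $N$ so large that the following holds for all $\mathbf p$, for each of the finitely many words $\mathbf u$ chosen above, and for the word $(\gamma_2,\gamma_1)$. If $\mathbf u$ has length $k$, the $\dim\fn^+$ largest absolute values of eigenvalues of $\Ad\psi(\xi)^{z_t}(\gamma_{\mathbf u})$ are $|t|^{2k}$ times those of $\ell(\mathbf u)|_{\fn^+}$. By \eqref{e-ratio} and \eqref{e-words},
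\[
\chi(\vL_{\mathbf p}(\gamma_{\mathbf u'}))-\chi(\vL_{\mathbf p}(\gamma_{\mathbf u}))=2\log|f|_{\mathbf p}.
\]

For $f=\varphi$ the right hand side is a positive constant. So $\vL_{\mathbf p}\neq0$, and it is determined within the family by its projective class. The functions $f_{k,l}$ then recover $\mathbf y$, by \eqref{e-legs}. Finally, the largest eigenvalue of $\ad\vL_{\mathbf p}(\gamma_2\gamma_1)$ is $2\log|t|$ plus a function of $\mathbf y$, and this recovers $s'$.

Hence $\mathbf p\mapsto[\vL_{\mathbf p}\circ\mathsf T^{-N}]$ is a continuous injection of the compact space $Y^{D-2}\times[0,s_0]$. By \eqref{e-return}, its image lies in $\PP(\mathcal V\cap\calL(\calC))$.
\end{proof}

\subsection{Proofs of the theorems}
We first record a topological fact. Here $G$ is again arbitrary.

\begin{Lemma}\label{l-top}
Let $X$ be a compact metrizable space of dimension at most $d$. Suppose that every neighbourhood of $x\in X$ contains a copy of $Y\times[0,1]^{d-1}$ for every star $Y$. Then no neighbourhood of $x$ is a manifold or a polyhedron.
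\end{Lemma}

\begin{proof}
Otherwise there are an integer $p_0$ and an open neighbourhood of $x$ in which every point has arbitrarily small open neighbourhoods $U$ with $\operatorname{rank}H^d_c(U)\leq p_0$. We use \v Cech cohomology with compact supports.

Embed $W=Y\times[0,1]^{d-1}$ in that neighbourhood, where $Y$ has $p>p_0+1$ legs. Let $W^\circ$ be the product of $Y$ without its endpoints and the open cube, so that $H^d_c(W^\circ)=\ZZ^{p-1}$. Take $U$ around the central point of $W$, with $U\cap W\subset W^\circ$. The map $H^d_c(U)\to H^d_c(U\cap W)$ is onto, because $\dim X\leq d$. The map $H^d_c(U\cap W)\to H^d_c(W^\circ)$ is onto, because $U\cap W$ contains a concentric smaller copy of $W^\circ$. So $p-1\leq p_0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-local}]
Suppose first that $G$ is of tube type. Since $D-2=d-1$, Proposition~\ref{p-embed} and Lemma~\ref{l-systole} give (1).

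The set of branched points is closed and invariant under the mapping class group. By Lemma~\ref{l-systole}, the length functions of $\rho_0\circ\mathsf T^N=\rho_0^{z_{\lambda^N}}$ converge projectively to $i(c,\cdot)h$, which is the point $[c]$ of Thurston's sphere. The orbit of $[c]$ is dense in that sphere \cite{FLP}. This gives (2).

For general simple $G$, apply the above to the adjoint group of $G_T$. The representations in $\calC$ lift to $G_T$. Indeed $\Delta$ lifts because $G_T$ is linear, $\sigma$ lifts because it factors through a free group, and the two lifts commute. Moreover the existence of a lift is constant on components and invariant under mapping classes. The lifts are maximal in $G$ and have the same length functions, because $G$ and $G_T$ have the same Cartan subspace and Weyl group. So (1) and (2) hold for $G$.

The first part of (3) follows from Lemmas~\ref{l-upper} and~\ref{l-top}. For the last part, let $Y$ have three legs. The loop $\mathbb S^1\to Y$ that runs out and back along each leg in turn, at constant speed, identifies no pair of antipodal points. Coning it off gives a map $a$ from the unit disc to $Y$ with $a(v)\neq a(-v)$ for $v\neq0$. Taking the product of $d-1$ copies of $a$ and the identity of $[-1,1]$, we get a map
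\[
\mathbb S^{2d-2}\to Y^{d-1}\times[-1,1]
\]
that identifies no pair of antipodal points. By the Borsuk--Ulam theorem, $Y^{d-1}\times[-1,1]$ does not embed in $\R^{2d-2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-main}]
Write $G=G_1\times\dots\times G_n$ with simple factors, so that $D=D_1+\dots+D_n$. By Lemma~\ref{l-cone}, $\calL(G)=\prod\calL(G_k)$, which is the statement on joins. Proposition~\ref{p-rankone} proves the theorem when all factors have rank one.

Suppose now that $G_1$ has higher rank. For each $k$ there is a non-zero element of $\calL(G_k)$ all of whose neighbourhoods contain a cube of dimension $D_k$. This follows from Theorem~\ref{t-local} in higher rank, and from $\ML\cong\R^{6g-6}$ in rank one. The boundary contains an open subset homeomorphic to
\[
\PP(\calL(G_1))\times\calL(G_2)\times\dots\times\calL(G_n).
\]
Taking a branched point in the first factor, we obtain a boundary point all of whose neighbourhoods contain $Y\times[0,1]^{d-1}$, for every star $Y$. So the dimension is at least $d$, and it equals $d$ by Lemma~\ref{l-upper}. By Lemma~\ref{l-top}, the boundary is neither a manifold nor a polyhedron, and in particular it is not a sphere.
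\end{proof}

\begin{Remark}\label{r-linear}
The dimension formula and Theorem~\ref{t-local} also hold for the connected linear groups locally isomorphic to $G$, such as $\Sp(2r,\R)$, $\SU(p,q)$ and $\SO_0(2,m)$. The boundary for such a group is contained in the boundary for the adjoint group, which gives the upper bound. The lifting argument in the proof of Theorem~\ref{t-local} shows that it contains all the products of stars constructed above.
\end{Remark}

\end{document}
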